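\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\op}[1]{\textnormal{\textsc{#1}}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Fully Dynamic Weighted Set Cover with Ratio $(1+\eps)f$\\
and Constant Worst-Case Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fully dynamic set cover asks for a cheap cover of a collection of at most $n$ elements that changes by insertions and deletions, where each element lies in at most $f$ sets. The \emph{recourse} is the number of sets that enter or leave the cover in one update. For the approximation ratio $O(\log n)$, constant worst-case recourse was recently achieved for arbitrary costs. Much less is known for ratios in terms of $f$, a regime that includes vertex cover. Bhattacharya, Cen and Panigrahi [STOC '26] obtain ratio $O(f)$ and recourse $O(\log n)$ for unit costs. Solomon and Uzrad [ICALP '26] obtain ratio $(2+\eps)f$ and recourse $O(fC/\eps)$ for costs in $[1/C,1]$.

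We give a deterministic polynomial-time algorithm with ratio $(1+\eps)f$ whose worst-case recourse depends only on $\eps$, and not on $n$, $f$ or the costs. The ratio is essentially optimal under the Unique Games Conjecture. The main component achieves ratio $f+O(\sqrt{f\log f})$ with an absolute constant as its worst-case recourse, in worst-case update time $O(f^2\log^4 n)$.
\end{abstract}

\section{Introduction}

Set cover is a basic problem of combinatorial optimization. Given a family of sets with positive costs, one seeks a cheapest subfamily that covers all of $n$ elements. The greedy algorithm has approximation ratio $O(\log n)$. The primal--dual algorithm \cite{BE81} has ratio $f$, where the \emph{frequency} $f$ bounds the number of sets containing any one element. The case $f=2$ includes weighted vertex cover. Under the Unique Games Conjecture, no polynomial-time algorithm has ratio $f-\delta$ for constants $f\ge2$ and $\delta>0$ \cite{KR08}.

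In the \emph{fully dynamic} problem, elements are inserted and deleted one at a time, and a good cover is required after every update. A long line of work has studied the time needed per update. The ratio $(1+\eps)f$ is attainable with small amortized \cite{BHN19} and worst-case \cite{BHNW21,SUZ24} update time. We are concerned with the \emph{recourse}, the number of sets added to or removed from the cover in one update. Fast updates do not imply small recourse, since the worst-case algorithms just cited prepare solutions in the background and switch to them all at once.

Recourse measures whether good covers can be chosen so that they vary slowly with the input. It is also the natural cost when a set is a server or a contract that is expensive to start and to stop. If only a few such changes can be made at a time, the bound must hold for each update and not just on average.

Gupta, Krishnaswamy, Kumar and Panigrahi \cite{GKKP17} obtained constant \emph{amortized} recourse, deterministically for ratio $O(\log n)$ and with randomization for ratio $O(f)$. Their only worst-case algorithm took exponential time, and they left polynomial-time algorithms with non-amortized guarantees as an open problem. For ratio $O(\log n)$ this problem has now been solved. After progress on unit and bounded costs \cite{BCP26,SU26}, Bhattacharya, Cen, Farokhnejad and Panigrahi \cite{BCFP26} obtained recourse $O(\log^2n)$ for arbitrary costs. Another recent paper \cite{W26} obtains, for arbitrary positive costs, ratio $O(\log n)$ with $O(1)$ recourse and $O(f\log n)$ update time, both in the worst case.

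These results give only a logarithmic ratio for vertex cover. For ratios in terms of $f$, the best worst-case bounds we know of are the following. For unit costs, a maximal matching gives ratio $f$ with recourse polynomial in $f$, and Bhattacharya, Cen and Panigrahi \cite{BCP26} give ratio $O(f)$ with recourse $O(\log n)$ and update time $O(f\log^3n)$. For costs in $[1/C,1]$, Solomon and Uzrad \cite{SU26} give ratio $(2+\eps)f$ with recourse $O(fC/\eps)$. They also show that the standard primal--dual solution, which buys the tight sets, can force recourse $\Omega(f)$. So the second half of the problem of \cite{GKKP17} remains:

\begin{mdframed}
\begin{center}\emph{Can an $O(f)$-approximate weighted set cover be maintained\\ in polynomial time with constant worst-case recourse?}\end{center}
\end{mdframed}

The algorithm of \cite{SU26} loses a factor of two because it holds an old and a new cover while moving between them. This raises a sharper question:

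\begin{mdframed}
\begin{center}\emph{Is constant worst-case recourse compatible with the best static ratio?}\end{center}
\end{mdframed}

We answer the first question positively, and the second positively up to a factor $1+\eps$.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a deterministic polynomial-time algorithm for fully dynamic set cover with arbitrary positive costs that has ratio $(1+\eps)f$ and worst-case recourse $O(\eps^{-12})$. For weighted vertex cover, it has ratio $2+\eps$ and worst-case recourse $O(\eps^{-3})$.
\end{theorem}

Our starting point is the consistent $k$-center algorithm of Łącki~\textcircled{r}~Haeupler~\textcircled{r}~Grunau~\textcircled{r}~Rozhoň~\textcircled{r}~Jayaram \cite{LHG24}. It keeps \emph{geometric} ranks, which certify the optimum and may change abruptly, apart from \emph{smooth} ranks, which determine the output. The two are never compared point by point. Instead, above every threshold there are at most as many smooth ranks as geometric ones, and an update moves $O(1)$ smooth ranks across each threshold. We carry this idea over to covering, with a dual solution in the geometric role. In \cite{LHG24} the comparison is maintained by a forest whose existence depends on the triangle inequality. We maintain it by a potential function with one term for each level.

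We also borrow from earlier work on set cover. The greedy moves in our main algorithm, and the idea of letting an element's weight decay below a base level, come from \cite{GKKP17}. Working with residual costs is the local-ratio method \cite{BE85}. Our debts resemble the dead weights of \cite{BHN19}, and Lemma~\ref{lem:closing} is a weighted relative of the reduction to insertion recourse in \cite{BCP26}.

\paragraph{Roadmap} Section~\ref{sec:overview} explains the ideas informally. Section~\ref{sec:formal} gives the algorithms and complete proofs.

\section{Technical Overview}\label{sec:overview}

We first describe why the primal--dual algorithm has large recourse. We then repair it for small $f$, and finally remove the dependence on $f$.

\subsection{Basic algorithm}

Assign a value $y(e)\ge0$ to each element so that two properties hold. \emph{Separation} says that the values in each set $S$ sum to at most its cost $c(S)$. \emph{Maximality} says that each element lies in a set where equality holds. These tight sets form a cover of cost at most $f\sum_ey(e)\le f\cdot\OPT$.

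Suppose one element makes an expensive set $S$ tight, and $S$ also covers a million elements whose cheapest sets have negligible total cost. Once the first element is deleted, $S$ must be replaced by a million sets. To prevent this, we sort the elements into levels by the cost of their cheapest set, and let an element rely only on dual values from its own level and below. But then a new value at a low level displaces values at higher levels. Their sets stop being tight, further values must grow, and the cascade can run through all levels.

\subsection{Debts and thresholds}

We let the output lag behind the dual solution. When a dual value disappears, each set it was paying for records a \emph{debt} of the same size and stays in the cover. The output then costs at most $f\sum_ey(e)$ plus the total debt.

We measure money at level $j$ in a unit $u_j$ that grows geometrically with $j$. The invariant is the analogue of the comparison in \cite{LHG24}. For every threshold $\theta$, the units of debt at levels $\ge\theta$ exceed an $\eps$ fraction of the units of dual value at those levels by at most a constant. Summing over thresholds bounds the debt by $O(\eps)\cdot\OPT$.

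An update disturbs each of these inequalities by a bounded amount. There are many thresholds, but a repair at the highest level that admits one helps \emph{all} lower thresholds at once, and the higher thresholds need no help. A bounded amount of repair per update therefore suffices, even if the cascade never ends. For this to work, a unit of new dual value must outweigh the damage it does higher up. That damage can be $f^2$ times as much money, so consecutive levels must be a factor of about $f^2/\eps$ apart. The resulting recourse is polynomial in $f/\eps$.

\subsection{Smooth ranks and our main algorithm}

To remove the dependence on $f$, we let a unit of dual value pay only $\gamma/f$ units to each of its sets, for a small constant $\gamma$. We call this payment a \emph{subsidy}. Each level has its own dual solution, which is separated with respect to the costs that remain after lower-level subsidies. A new unit now displaces only $O(\gamma)$ units in total.

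Subsidies alone no longer cover all elements. Each element therefore gets a \emph{smooth rank}, the level at which it is currently paid for. When many elements of high rank lie in one set, we buy that set on credit and lower their ranks, as the greedy algorithm would. When a debt is shared by too few elements, their ranks rise.

\paragraph{Constant recourse} The certificate must not shrink when ranks fall, because the sets it accounts for leave the output only gradually. We keep a certificate and a draft at each level. The draft slowly copies the elements of high rank, and it replaces the certificate only when it is twice as large. The certificate can thus change completely in one step while the output does not change at all.

\paragraph{Approximation ratio} A subsidy is paid $D$ levels above the dual value that generates it, where a unit is worth $2^D$ times more. This does not affect the recourse. It makes the subsidies much larger than the debts, and the subsidies cost only about $f\cdot\OPT$. The ratio is $f+O(f/2^D+D2^D)$, and we choose $D$ to balance the two error terms.

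\section{Formal proof}\label{sec:formal}

Theorem~\ref{thm:main} follows from two technical statements. Both hold for arbitrary positive costs.

\begin{theorem}\label{thm:small}
For every $\eps\in(0,1]$ there is a deterministic polynomial-time algorithm with ratio $(1+3\eps)f$ and worst-case recourse $O(f^4/\eps^3)$.
\end{theorem}

\begin{theorem}\label{thm:large}
There is a deterministic algorithm with ratio $f+O(\sqrt{f\log f})$, worst-case recourse $O(1)$, and worst-case update time $O(f^2\log^4n)$.
\end{theorem}

Using Theorem~\ref{thm:large} for $f\le\log n$ and the algorithm of \cite{W26} otherwise gives ratio $O(\min\{f,\log n\})$, constant worst-case recourse and $O(f\log^5n)$ worst-case update time. We have not optimized the constants, which are large. We do not know whether Theorem~\ref{thm:small} can be achieved with polylogarithmic update time, or whether the recourse in Theorem~\ref{thm:main} must grow as $\eps\to0$.

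After fixing notation in Section~\ref{sec:notation}, we prove two general lemmas in Section~\ref{sec:invariants}. Sections~\ref{sec:small} and~\ref{sec:large} contain the two algorithms, and Section~\ref{sec:finish} combines them.

\subsection{Basic notation}\label{sec:notation}

There is a finite family of sets $S$ with costs $c(S)>0$. Initially no element is present. An inserted element comes with the nonempty list of sets containing it. The bounds $n\ge2$ on the number of present elements and $f\ge2$ on their frequency are known in advance. ``Element'' always means a present element, and we identify a set with the elements it contains.

Let $c_e$ be the cost of a cheapest set containing $e$, and let $\OPT$ be the current optimum, so $c_e\le\OPT$. For a vector $v$ indexed by elements, write $v(S)=\sum_{e\in S}v(e)$ and $|v|=\sum_e|v(e)|$. Arithmetic, comparisons and integer parts of logarithms take unit time.

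\subsection{Basic definitions and invariants}\label{sec:invariants}

Both algorithms use integer levels $j$ with units $u_j=u_0\lambda^j$, for some $u_0>0$ and $\lambda\ge2$.

\begin{definition}[Funds]
Each set $S$ is \emph{open} or \emph{closed}. At each level it has a \emph{subsidy} $\sigma_j(S)\ge0$ and a \emph{debt} $p_j(S)\ge0$, finitely many of which are nonzero. Initially all are zero and all sets are closed. Put
\[
F_j(S)=\sum_{i\le j}u_i\bigl(\sigma_i(S)+p_i(S)\bigr),\qquad F(S)=F_\infty(S),\qquad \varphi(S)=\min\{1,F(S)/c(S)\}.
\]
Whenever a subsidy $\sigma_j(S)$ decreases, the debt $p_j(S)$ increases by the same amount. We call this a \emph{conversion}. It changes no $F_i(S)$.
\end{definition}

The first lemma takes care of removing sets from the output.

\begin{lemma}[Closing Lemma]\label{lem:closing}
Let $R$ be an integer. Suppose that, while processing any one update, an algorithm opens at most $R$ sets and decreases the values $\varphi(S)$ by at most $R$ in total. Suppose it then closes the $2R$ most expensive open sets with $F(S)<c(S)$, or all of them if there are fewer. Then after every update there are at most $\sum_S\varphi(S)$ open sets, and they cost at most $\sum_SF(S)$.
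\end{lemma}
\begin{proof}
For $\tau>0$, let $N_\tau$ be the number of open sets of cost at least $\tau$, minus $\sum_{S:c(S)\ge\tau}\varphi(S)$. We show by induction that $N_\tau\le0$ after every update. Just before the closings, $N_\tau\le2R$. If $2R$ sets of cost at least $\tau$ are closed, we are done. Otherwise every remaining open set of cost at least $\tau$ has $\varphi(S)=1$, and again $N_\tau\le0$. Small $\tau$ gives the first claim. Integrating over $\tau$ bounds the cost by $\sum_Sc(S)\varphi(S)\le\sum_SF(S)$.
\end{proof}

\paragraph{Rounds} Each algorithm has a potential $\Phi_j$ for every level. The potentials start at zero, and finitely many are nonzero at any time. The \emph{excess} at threshold $\theta$ is $E_\theta=\sum_{j\ge\theta}\Phi_j$. Each algorithm also has repair \emph{steps}, each with a level and a positive \emph{gain}, and two parameters $a,b>0$.

An update is processed in three stages. First it is applied to the state. Then comes a \emph{round}: we repeatedly perform an available step of highest level, until the total gain is at least $K=a+b$ or no step is available. Finally, sets are closed as in Lemma~\ref{lem:closing}. Closing will not affect the potentials.

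\begin{lemma}[Smoothing Lemma]\label{lem:smooth}
Suppose that every round terminates and that the following hold, where $J\in\mathbb Z\cup\{-\infty\}$ may depend on the round.
\begin{enumerate}
\item[(S1)] Applying an update raises each $E_\theta$ by at most $a$.
\item[(S2)] A step performed at level $j$ lowers $E_\theta$ by at least its gain if $\theta\le j$, and raises $E_\theta$ by at most $b$ if $\theta>j$.
\item[(S3)] If no step is available at any level $\ge\theta$, then $E_\theta\le0$.
\item[(S4)] No step of the round raises $E_\theta$ for $\theta>J$.
\end{enumerate}
Then after every round $E_\theta\le b$ for all $\theta$, and $\sum_ju_j\Phi_j\le b\,u_J$, where $u_{-\infty}=0$.
\end{lemma}
\begin{proof}
Fix $\theta$. By induction and (S1), $E_\theta\le a+b$ at the start of the round. Suppose first that every step of the round has level at least $\theta$. Either the total gain reaches $a+b$ or no step is left, so the round ends with $E_\theta\le0$ by (S2) or (S3).

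Otherwise, consider the last step of level below $\theta$. Just before it, $E_\theta\le0$ by (S3). Just after it, $E_\theta\le b$, and $E_\theta\le0$ if $\theta>J$. All later steps lower $E_\theta$. Hence
\[
\sum_ju_j\Phi_j=\sum_\theta(u_\theta-u_{\theta-1})E_\theta\le b\sum_{\theta\le J}(u_\theta-u_{\theta-1})=b\,u_J.\qedhere
\]
\end{proof}

\subsection{Algorithm for small frequency}\label{sec:small}

Let $\lambda=\lceil4f^2/\eps\rceil$ and $u_j=\eps\lambda^j$. Element $e$ has the fixed level $\ell(e)=\lfloor\log_\lambda c_e\rfloor$ and a dual value $y(e)\ge0$. The subsidy $\sigma_j(S)$ is the total dual value of the level-$j$ elements of $S$, divided by $u_j$. Call $e$ \emph{secure} if some $S\ni e$ has $\sum_{i\le\ell(e)}u_i\sigma_i(S)\ge c(S)$. We output the open sets and maintain three invariants.
\begin{enumerate}
\item[(A1)] $y(S)\le(1+\eps)c(S)$ for every $S$.
\item[(A2)] Every set with $y(S)\ge c(S)$ is open.
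\item[(A3)] Every element $e$ lies in an open set $S$ with $F_{\ell(e)}(S)\ge c(S)$.
\end{enumerate}

\paragraph{Updates} To insert $e$, put $y(e)=0$, open a cheapest set $S\ni e$, and add $c_e/u_{\ell(e)}$ to $p_{\ell(e)}(S)$. To delete $e$, lower $y(e)$ to zero, with conversions, and remove $e$.

\paragraph{Steps at level $j$} We use the first of the following that applies.
\begin{enumerate}
\item \op{Grow}. Take an element $e$ of level $j$ that is not secure, and add $u_j$ to $y(e)$. For each $S\ni e$ that violates (A1), lower the values of elements of $S$ of level above $j$ until (A1) holds with equality. Open every $S\ni e$ with $y(S)\ge c(S)$. The gain is $\eps/2$.
\item \op{Forgive}. Take a set with $p_j(S)>0$ and lower this debt by $\min\{1,p_j(S)\}$. The gain is the amount removed.
\end{enumerate}

\begin{lemma}\label{lem:Avalid}
The steps are well defined and (A1)--(A3) always hold. A \op{Grow} step at level $j$ removes at most $fu_j$ dual value.
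\end{lemma}
\begin{proof}
In \op{Grow}, $e$ is not secure. So after the increase, the values of level at most $j$ in any $S\ni e$ sum to less than $c(S)+u_j\le(1+\eps)c(S)$. Thus (A1) can be restored using higher levels only, by removing at most $u_j$ per set. Only sets containing $e$ gain dual value, so (A2) is restored too.

The only operation that lowers some $F_i(S)$ is \op{Forgive}, and it does so only for $i\ge j$. At that time no \op{Grow} is available at any level $\ge j$. All elements of those levels are therefore secure, and they satisfy (A3) by (A2). Finally, a set is closed only if $F(S)<c(S)$, and such a set plays no part in (A2) or (A3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We apply Lemma~\ref{lem:smooth} with $a=4f\lambda/\eps$, $b=\eps/2$, $J=\max_e\ell(e)$, and
\[
\Phi_j=\sum_Sp_j(S)-\frac{\eps}{u_j}\sum_{e:\ell(e)=j}y(e).
\]
An insertion adds at most $\lambda/\eps$ to one potential. By (A1), a deleted element has $y(e)\le2c_e\le(2\lambda/\eps)u_{\ell(e)}$, so a deletion adds at most $(f+\eps)\cdot2\lambda/\eps\le a$. This gives (S1).

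A \op{Grow} step lowers $\Phi_j$ by $\eps$. By Lemma~\ref{lem:Avalid}, it raises the potentials of the levels in $(j,J]$ by at most $(f+\eps)fu_j/u_{j+1}\le2f^2/\lambda\le\eps/2$ in total. It changes no other potential. A \op{Forgive} step only lowers $\Phi_j$. This gives (S2) and (S4). If no step is available at levels $\ge\theta$, there is no debt at those levels, which gives (S3).

\textbf{Recourse and time.} A round has at most $2K/\eps+1$ \op{Grow} steps, each opening at most $f$ sets. It forgives at most $K+1$ units of debt. A set with debt at level $j$ once contained an element of level $j$, so $c(S)\ge u_j$, and forgiving $t$ units lowers $\varphi(S)$ by at most $t$. Lemma~\ref{lem:closing} therefore applies with $R=O(fK/\eps)=O(f^4/\eps^3)$, and the recourse is at most $3R$.

Each \op{Forgive} step has gain $1$ or clears a debt. Every level in use equals $\lfloor\log_\lambda c(S)\rfloor$ for some set $S$, so there are polynomially many debts. Hence rounds terminate in polynomial time.

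\textbf{Approximation.} The open sets form a cover by (A3). Summing (A1) over an optimal cover gives $|y|\le(1+\eps)\OPT$. By Lemma~\ref{lem:smooth},
\[
\sum_{j,S}u_jp_j(S)\le\eps|y|+b\,u_J\le\eps|y|+\eps\,\OPT.
\]
The subsidies are worth at most $f|y|$. By Lemma~\ref{lem:closing}, the cover costs at most $((f+\eps)(1+\eps)+\eps)\OPT\le(1+3\eps)f\cdot\OPT$.
\end{proof}

\subsection{Algorithm for arbitrary frequency}\label{sec:large}

In this section $u_j=2^j$. Let $L$ be the least power of two with $L\ge\max\{2,\log_2n\}$, and put
\[
\gamma=2^{-12},\qquad \eta=\frac{\gamma}{fL^2},\qquad D=\Bigl\lceil\tfrac12\log_2\frac{f}{\log_2f}\Bigr\rceil\ge1.
\]

\subsubsection{Smooth ranks and certificates}

Let $\beta(e)=\lfloor\log_2c_e\rfloor$ and $\beta(S)=\lfloor\log_2c(S)\rfloor$, so $\beta(e)\le\beta(S)$ for $e\in S$. The \emph{window} $W(\cdot)$ of an element or a set consists of the levels from $\beta(\cdot)-L$ to $\beta(\cdot)$. The \emph{mass} of $e$ at level $j$ is
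\[
\mu_j(e)=\max\{2^{j-\beta(e)},1/L\}\ \text{ for }j\in W(e),\qquad \mu_j(e)=0\ \text{ otherwise}.
\]
Masses are multiples of $\eta$ and at most $1$. Also $\sum_j\mu_j(e)\le4$, and $\mu_{j+1}(e)\le2\mu_j(e)$ for $j\in W(e)$.

\begin{definition}[Smooth Ranks]
Each element has a rank $s(e)\in W(e)$. If $s(e)=\beta(e)$, the element is \emph{private}. Otherwise it is a \emph{member} of exactly one set containing it. The \emph{demand} at level $j$ is the vector $x_j$ with $x_j(e)=\mu_j(e)$ if $s(e)\ge j$, and $x_j(e)=0$ otherwise.

Each level $j$ has at most one \emph{job}, which consists of a target set $S_j$ and a counter $q_j>0$. If there is no job, $q_j=0$. We put $m_j(S)=\infty$ if $S$ is the target of a job at level $j+1$. Otherwise $m_j(S)$ is the sum of $\mu_j(e)$ over the members $e$ of $S$ of rank $j$.
\end{definition}

The output consists of the open sets and one fixed cheapest set for each private element.

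\begin{definition}[Certificates]
Each level $j$ has a \emph{certificate} $y_j$ and a \emph{draft} $z_j$. These are vectors whose entries at $e$ are multiples of $\eta$ in $[0,\mu_j(e)]$. If both $j$ and $j+D$ lie in $W(S)$, then
\[
\sigma_{j+D}(S)=\frac\gamma f\bigl(y_j(S)+z_j(S)\bigr).
\]
All other subsidies are zero. The \emph{residual cost} and the \emph{capacity} of $S$ at level $j$ are
\[
r_j(S)=\max\Bigl\{0,\ c(S)-\sum_{i<j}2^i\sigma_i(S)\Bigr\},\qquad \capa_j(S)=1+\frac{r_j(S)}{2^{j-1}}.
\]
\end{definition}

We will use two facts repeatedly. Lowering an entry of $y_j$ or $z_j$ by $t$ converts at most $\gamma t$ units in total, all at level $j+D$. Also, $r_j(S)=c(S)$ for $j\le\beta(S)-L$, and so
\begin{equation}\label{eq:low}
\capa_j(S)>2^L\ge n\qquad\text{for }j\le\beta(S)-L.
\end{equation}

\begin{definition}[Valid State]
A state is \emph{valid} if the following hold for all $j$ and $S$.
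\begin{enumerate}
\item[(B1)] Separation: $y_j(S)\le\capa_j(S)$ and $z_j(S)\le\capa_j(S)$.
\item[(B2)] If $m_j(S)>0$, then $S$ is open and $F_j(S)\ge c(S)$. If $m_j(S)>0$ or $p_j(S)>0$, then $j\in W(S)$.
\item[(B3)] If level $j$ has a job, then $q_j\le x_j(S_j)$ and $p_{j-1}(S_j)\ge1$.
\item[(B4)] If $m_j(S)=0$, then $p_j(S)=0$ or $p_j(S)\ge1$.
\end{enumerate}
\end{definition}

By (B2), the output of a valid state is a cover. Separation gives the lower bound on the optimum.

\begin{lemma}[Lower Bound on OPT]\label{lem:opt}
In a valid state, $T=\sum_j2^j(|y_j|+|z_j|)$ satisfies
\[
T\le\Bigl(\frac{f}{\gamma2^D}+4D+10\Bigr)\OPT.
\]
\end{lemma}
\begin{proof}
Fix a set $S$ and let $T_j=2^j(y_j(S)+z_j(S))$, which vanishes for $j>\beta(S)$. The levels below $W(S)$ contribute at most $2n\cdot2^{\beta(S)-L}\le2c(S)$ to $\sum_jT_j$.

Let $k$ be the highest level of $W(S)$ with $r_k(S)>0$. It exists because the lowest level of $W(S)$ qualifies. Each $j\in W(S)$ with $j<k-D$ generates a subsidy worth $(\gamma2^D/f)T_j$ at a level below $k$. Since $r_k(S)>0$, these levels contribute less than $fc(S)/(\gamma2^D)$.

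For the other levels of $W(S)$, (B1) gives $T_j\le2^{j+1}+4r_j(S)$. The first terms sum to at most $4c(S)$. At most $D+1$ of the second terms are nonzero, and each is at most $4c(S)$. Adding these bounds and summing over an optimal cover proves the lemma.
\end{proof}

\subsubsection{Operations}

\paragraph{Lifting} Suppose $m_j(S)=0$. To \emph{lift} $t\le p_j(S)$ units from $(S,j)$, subtract $t$ from $p_j(S)$ and add $2^{j-i}t$ to $p_i(S)$, where $i$ is the lowest level above $j$ with $m_i(S)>0$. If there is no such level, the $t$ units are forgiven. Every update and every step ends by \emph{tidying}: we lift the whole debt from each pair $(S,j)$ with $m_j(S)=0$ and $0<p_j(S)<1$. A lift never creates another such pair at its destination.

\paragraph{Updates} An inserted element is private, and its entries in all $y_j$ and $z_j$ are zero. To delete $e$, subtract $x_j(e)$ from $q_j$ for every job whose target contains $e$. Then lower all entries $y_j(e),z_j(e)$ to zero, with conversions, and remove $e$. Whenever a counter drops to zero or below, its job ends and the counter is set to zero.

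\paragraph{Steps at level $j$} We use the first of the following that applies. The \emph{gain} of a step is its nominal gain, given in brackets, plus a quarter of the total amount it lifts, including in its tidying.
\begin{enumerate}
\item \op{Pull}. If level $j$ has a job, take $e\in S_j$ with $x_j(e)>0$. Make $e$ a member of $S_j$ of rank $j-1$, and subtract $\mu_j(e)$ from $q_j$. [$\sum_{i=j}^{s}\mu_i(e)$, where $s$ is the old rank of $e$.]
\item \op{Start}. If some $S$ has $x_j(S)\ge\capa_j(S)$, open $S$ and create a job with target $S$. Set both $q_j$ and $p_{j-1}(S)$ to $\capa_j(S)$, overwriting the old debt. [$1/2$.]
\item \op{Raise}. If some $S$ has $0<24\,m_j(S)<p_j(S)$, take a member $e$ of $S$ of rank $j$ and increase its rank to $j+1$. It remains a member of $S$ unless it becomes private. [$2\mu_j(e)$.]
\item \op{Carry}. If some $S$ has $m_j(S)=0$ and $p_j(S)\ge1$, lift one unit from $(S,j)$. [$0$.]
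\item \op{Erase}. If some $e$ has $x_j(e)=0$ and $t=z_j(e)>0$, set $z_j(e)=0$. [$t/2$.]
\item \op{Fill}. If some $e$ has $z_j(e)<x_j(e)/2$, increase $z_j(e)$ by $t=x_j(e)-z_j(e)$. Then \emph{trim}: while $v(S)>\capa_i(S)$ for some $S\ni e$, $i>j+D$ and $v\in\{y_i,z_i\}$, subtract $\eta$ from a positive entry of $v$ in $S$. [$t/2$.]
\item \op{Swap}. If $|z_j|>2|y_j|$, exchange $y_j$ and $z_j$. [$1/(2L)$.]
\end{enumerate}
Every gain is at least $\eta/2$, so rounds terminate. When a step is performed at level $j$, there is no job at a higher level, because \op{Pull} would be available there.

\begin{lemma}[Validity Lemma]\label{lem:valid}
All operations are well defined and keep the state valid. An update or a step lifts at most $2$ units. A step at level $j$ lifts only from levels $\ge j$. A \op{Fill} trims at most $8\gamma t$ in total.
\end{lemma}
\begin{proof}
\textbf{Separation.} Lowering entries only increases capacities, and \op{Swap} changes no subsidy. It remains to consider \op{Fill}. Since \op{Erase} does not apply, $z_j\le x_j$ entrywise, both before and after the step. Since \op{Pull} and \op{Start} do not apply, $x_j(S)<\capa_j(S)$ for all $S$. Thus $z_j$ remains separated.

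The new subsidy affects only capacities $\capa_i(S)$ with $S\ni e$, $j\in W(S)$ and $i>j+D$. It lowers each by at most $2^{j+D+1-i}\gamma t/f$, and trimming then restores (B1). Only levels $i\le\beta(S)$ can need trimming, so at most $2fL$ triples $(S,i,v)$ are involved. For each triple we trim at most the loss in capacity plus $\eta$. As $t>1/(2L)$, the total is at most
\[
2f\cdot\frac{2\gamma t}{f}+2fL\eta=4\gamma t+\frac{2\gamma}{L}\le8\gamma t.
\]

\textbf{Funding.} In \op{Start}, $x_j(S)\ge\capa_j(S)$ and \eqref{eq:low} give $\beta(S)-L<j\le\beta(S)$, so $j-1\in W(S)$. Afterwards,
\[
F_{j-1}(S)\ge\sum_{i<j}2^i\sigma_i(S)+r_j(S)\ge c(S).
\]
Hence the overwrite is harmless at levels $\ge j-1$, and it changes nothing at lower levels.

In \op{Pull}, the element exists by (B3). Its new rank satisfies $\beta(e)-L\le\beta(S_j)-L\le j-1<\beta(e)$, and (B2) already holds for $(S_j,j-1)$ because of the job. \op{Raise} preserves (B2) because $F_{j+1}(S)\ge F_j(S)$ and $j+1\le\beta(e)\le\beta(S)$. A lift lowers $F_i(S)$ only at levels with $m_i(S)=0$. Conversions lower no funds, and a set with $F(S)\ge c(S)$ is never closed.

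\textbf{Jobs.} (B3) holds when a job starts. The vector $x_j$ decreases only through a deletion or a \op{Pull} at a level $\le j$. No step below level $j$ is performed while level $j$ has a job. In the remaining cases, $q_j$ drops by as much as $x_j(S_j)$ does, or the job ends. Nothing is lifted from $(S_j,j-1)$ during the job, since $m_{j-1}(S_j)=\infty$.

\textbf{Lifts.} Tidying restores (B4). The end of a job causes no tidying, because the debt in question is at least $1$. So tidying has three sources. A pair that loses its last member contributes less than one unit, and there is at most one such pair. The remainder after a \op{Carry} contributes less than one unit. Newly converted debt contributes at most $8\gamma$ units. An update has only the first and third sources. A step has only one source, apart from the unit lifted by \op{Carry}. In a step at level $j$, all these pairs have level at least $j$.
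\end{proof}

\subsubsection{The potential}

Define $g(m,p)=p+\min\{12m,\,p/2\}$ and
\[
\Phi_j=4|x_j|-2q_j+|z_j-x_j|+\sum_Sg\bigl(m_j(S),p_j(S)\bigr)-200\,|y_j|.
\]
The function $g$ is nondecreasing in both arguments, and a unit of new debt raises it by at most $3/2$. Lifting $t$ units from level $j$ lowers $\Phi_j$ by $t$ and raises one higher potential by at most $3t/4$. We now verify the conditions of Lemma~\ref{lem:smooth} with
\[
a=802,\qquad b=7,\qquad J=D+\max_e\beta(e).
\]

\begin{lemma}[Update Lemma]\label{lem:update}
Condition (S1) holds.
\end{lemma}
\begin{proof}
Inserting $e$ raises $\Phi_j$ by at most $5\mu_j(e)$, which sums to at most $20$. Deleting $e$ increases none of $4|x_j|-2q_j$, $|z_j-x_j|$ and $m_j(S)$. The lost certificate entries cost at most $200\sum_j\mu_j(e)\le800$. Conversions cost at most $\frac32\cdot8\gamma$, and tidying costs at most $\frac34\cdot2$.
\end{proof}

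\begin{lemma}[Stability Lemma]\label{lem:stable}
If no step is available at levels $\ge j$, then $p_j(S)\le24\,m_j(S)$ for all $S$, and $\Phi_j\le0$. In particular, (S3) holds.
\end{lemma}
\begin{proof}
There is no job at level $j$ or $j+1$, so $q_j=0$ and $\sum_Sm_j(S)\le|x_j|$. Neither \op{Raise} nor \op{Carry} applies, so (B4) gives $p_j(S)\le24\,m_j(S)$. Hence the $g$-terms sum to at most $36|x_j|$. Neither \op{Erase} nor \op{Fill} applies, so $x_j/2\le z_j\le x_j$ entrywise. As \op{Swap} does not apply, $|x_j|\le2|z_j|\le4|y_j|$. Therefore
\[
\Phi_j\le\bigl(4+\tfrac12+36\bigr)|x_j|-200|y_j|\le(162-200)|y_j|\le0.\qedhere
\]
\end{proof}

\begin{lemma}[Step Lemma]\label{lem:step}
Conditions (S2) and (S4) hold.
\end{lemma}
\begin{proof}
Consider a step at level $j$. By Lemma~\ref{lem:valid}, its lifts lower each $E_\theta$ with $\theta\le j$ by at least a quarter of the amount lifted, and raise any $E_\theta$ by at most $3/2$. It suffices to show that the rest of the step lowers $E_\theta$ by the nominal gain for $\theta\le j$, and raises it by at most $5$ for $\theta>j$. For \op{Carry} there is nothing more to show.

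\textbf{Pull.} The demand of $e$ vanishes at each level $i$ from $j$ to its old rank. This lowers $4|x_i|+|z_i-x_i|$ by at least $3\mu_i(e)$. The term $-2q_j$ rises by at most $2\mu_j(e)$. No value $m_i(S)$ increases, since $m_{j-1}(S_j)$ was infinite. So each of these potentials $\Phi_i$ drops by at least $\mu_i(e)$, and no potential rises.

\textbf{Start.} The potential $\Phi_j$ drops by $2\capa_j(S)$, and $\Phi_{j-1}$ rises by at most $\frac32\capa_j(S)$. The net drop is at least $\frac12\capa_j(S)\ge\frac12$.

\textbf{Raise.} Since $12m_j(S)<p_j(S)/2$, the potential $\Phi_j$ drops by $12\mu_j(e)$. The new demand raises $\Phi_{j+1}$ by at most $5\mu_{j+1}(e)\le\min\{5,10\mu_j(e)\}$. Before the step, Lemma~\ref{lem:stable} gives $12m_{j+1}(S)\ge p_{j+1}(S)/2$, so the increase of $m_{j+1}(S)$ does not change $g$. The net drop is at least $2\mu_j(e)$.

\textbf{Erase.} The term $|z_j-x_j|$ drops by $t$, and conversions raise $\Phi_{j+D}$ by at most $\frac32\gamma t\le t/2\le1/2$.

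\textbf{Fill.} The term $|z_j-x_j|$ drops by $t\le1$. Each trimmed unit raises higher potentials by at most $200+\frac32\gamma\le201$, including its conversions. By Lemma~\ref{lem:valid}, the total rise is at most $201\cdot8\gamma t\le t/2$.

\textbf{Swap.} Use $y_j,z_j$ for the vectors before the step. We have $x_j/2\le z_j\le x_j$ and $z_j\ne0$, so $|z_j|\ge1/(2L)$. The new distance term is $|y_j-x_j|\le|y_j|+|x_j|\le\frac52|z_j|$. The last term of $\Phi_j$ drops by $200(|z_j|-|y_j|)\ge100|z_j|$. The net drop exceeds $1/(2L)$.

This proves (S2). Demands, nonzero entries, jobs and destinations of lifts occur only at levels up to $\max_e\beta(e)$. Conversions occur at most $D$ levels higher. So no step raises a potential above level $J$, which is (S4).
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:large}}

\paragraph{Recourse} Here $K=809$, and the steps of a round other than the last have total gain less than $K$. Only \op{Start} opens a set, so at most $2K+1$ sets are opened per update. At most $4K+4$ units are lifted, counting the update itself and the last step.

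A value $\varphi(S)$ decreases only when debt is forgiven, since the overwrite in \op{Start} leaves $\varphi(S)=1$. Forgiving $t$ units at a level $j\le\beta(S)$ lowers $\varphi(S)$ by at most $2^jt/c(S)\le t$. So Lemma~\ref{lem:closing} applies with $R=4K+4$.

A step that makes an element private, or ends its being private, has gain at least $1$, because $\mu_{\beta(e)}(e)=1$ and $\mu_{\beta(e)-1}(e)=1/2$. Hence the private elements change at most $K+2$ times per update. The recourse is at most $3R+K+2=O(1)$.

\paragraph{Approximation} By (B3) we have $q_j\le|x_j|$, so
\[
\Phi_j\ge2|x_j|+\sum_Sp_j(S)-200|y_j|.
\]
A private element has $x_{\beta(e)}(e)=1$ and $c_e<2\cdot2^{\beta(e)}$. Multiply the displayed inequality by $2^j$, sum over $j$, and apply Lemma~\ref{lem:smooth} to get
\[
\sum_{e\text{ private}}c_e+\sum_{j,S}2^jp_j(S)\le200\,T+7\cdot2^J\le200\,T+7\cdot2^D\,\OPT.
\]
Each element lies in at most $f$ sets, so $\sum_{j,S}2^j\sigma_j(S)\le\gamma2^DT$. By Lemmas~\ref{lem:closing} and~\ref{lem:opt}, the approximation ratio is at most
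\[
(\gamma2^D+200)\Bigl(\frac f{\gamma2^D}+4D+10\Bigr)+7\cdot2^D
=f+O\Bigl(\frac f{2^D}+D2^D\Bigr)=f+O\bigl(\sqrt{f\log f}\bigr).
\]

\paragraph{Update time} For each set $S$ and each $j\in W(S)$, we store $p_j(S)$, the list of members of rank $j$ and their total mass. We also store the sum and the list of positive entries in $S$ of each of $x_j,y_j,z_j$. These records are created on first use. Levels outside $W(S)$ need no record, by \eqref{eq:low} and (B2).

For each level, we store its job, the totals $|y_j|$ and $|z_j|$, and lists of the sets that permit \op{Start}, \op{Raise} or \op{Carry}. For each of the two vectors, we list the elements that would permit \op{Erase} or \op{Fill} if that vector were the draft. One bit says which vector is the draft, so \op{Swap} flips this bit.

The nonempty levels, and the levels with an available step, are kept in balanced search trees. So are the open sets with $F(S)<c(S)$, ordered by cost. These trees have size $O(nL)$, for the following reasons. For very low $\theta$ we always have $E_\theta\le a+b$, and $\sum_j(|y_j|+|z_j|)\le8n$. So there are $O(n)$ units of debt and subsidy in total. By (B4), only $O(n)$ levels outside the windows of the elements carry debt. By Lemma~\ref{lem:closing}, there are $O(n)$ open sets.

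Call a change to one entry of some $x_j$, $y_j$ or $z_j$ \emph{elementary}. Each subtraction of $\eta$ counts as one such change, and \op{Swap} makes none. An update makes $O(L)$ elementary changes. A \op{Pull} makes at most $L+1$ of them, and at most $L$ times its gain. A \op{Fill} makes at most $1+8\gamma t/\eta$, where $t\le1$ is at most twice its gain. Every other step makes at most one. As all gains are at least $\eta/2$, an update and its round involve $O(1/\eta)=O(fL^2)$ steps and elementary changes.

Each of these touches $O(f)$ sets. Recomputing the capacities of one set, tidying it and updating the lists takes $O(L)$ tree operations. The worst-case update time is therefore $O(fL^2\cdot fL\log n)=O(f^2\log^4n)$. \qed

\subsection{Finishing the proof of the main theorem}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There is a threshold $f_0=O(\eps^{-2}\log(2/\eps))$ such that the ratio in Theorem~\ref{thm:large} is at most $(1+\eps)f$ for all $f\ge f_0$. For such $f$ we use that algorithm, whose recourse is $O(1)$. For $f<f_0$ we use Theorem~\ref{thm:small} with $\eps/3$ in place of $\eps$. Its ratio is $(1+\eps)f$ and its recourse is
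\[
O(f_0^4/\eps^3)=O\bigl(\eps^{-11}\log^4(2/\eps)\bigr)=O(\eps^{-12}).
\]
For weighted vertex cover, the edges are the elements and $f=2$. Theorem~\ref{thm:small} with $\eps/6$ gives ratio $2+\eps$ and recourse $O(\eps^{-3})$. Both algorithms are deterministic, so all guarantees hold against an adaptive adversary.
\end{proof}

\end{document}
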